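# Countably many or as many as possible: the codings of every point of an overlapping self-similar set

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every base $q\in(1,2)$ we prove a dichotomy valid at every point $x$. Either $x$ has at most countably many $q$-expansions, or its expansions have $(2/q)^{n+o(n)}$ prefixes of length $n$. Consequently the Bernoulli convolution has a local dimension at every point of its support, and this dimension takes exactly two values. The proof rests on a general lower bound for fibres of self-similar coding maps, matching Shmerkin's upper bound. It also shows that every line of irrational slope through the open unit square meets the Sierpiński carpet in dimension exactly $\log 8/\log 3-1$.

## 1. Introduction

Dajani, Jiang, Kong, Li and Xi [DJKLX] studied how many codings a point of an overlapping self-similar set can have, and how this number relates to local dimension. They were motivated by non-integer base expansions and Bernoulli convolutions, but assumed that all overlaps are complete, and they asked about removing that assumption. We treat the motivating problem itself.

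### Notation

Let $0<\lambda<1$ and let $D\subset\mathbb R$ be finite, with $|D|\ge2$. For a finite or infinite word $w$ over $D$, put $\pi(w)=\pi_\lambda(w)=\sum_{i\ge1}w_i\lambda^i$. For $w\in D^n$, put
$$f_w(x)=\pi(w)+\lambda^nx,\qquad T_w=f_w^{-1}.$$
The points $T_wx$, including $x$ itself, are the *descendants* of $x$.

The attractor is $E=\pi(D^{\mathbb N})$. The *codings* of $x$ are the infinite words in $\pi^{-1}(x)$. The number of their prefixes of length $n$ is
$$N_n(x)=\#\{w\in D^n:T_wx\in E\}.$$
We give $D^{\mathbb N}$ the metric in which cylinders of length $n$ have diameter $\lambda^n$. Its dimension is $s=\log|D|/\log(1/\lambda)$. A coding is *normal* if every word of length $l$ occurs in it with frequency $|D|^{-l}$, for all $l$.

The pair $(\lambda,D)$ is *exponentially separated* if there is $c>0$ such that, for infinitely many $n$, all distinct $v,w\in D^n$ satisfy $|\pi(v)-\pi(w)|\ge c^n$.

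Expansions in base $q\in(1,2)$ are the case $\lambda=1/q$, $D=\{0,1\}$. Here $E=I_q=[0,1/(q-1)]$. The Bernoulli convolution $\nu_q$ is the image of the fair coin measure under $\pi$. Exponential separation holds outside a set of bases of Hausdorff dimension zero, and for all rational $q$; see [H] and [Sh, §1.2].

Let $U_q$ be the set of points with a unique expansion, and put $d(q)=\dim_HU_q$. The function $d$ is continuous and less than $1$ on $(1,2)$, and it vanishes up to the Komornik–Loreti constant $1.787\ldots$ [GS, KKL, AK]. Write $\varphi=(1+\sqrt5)/2$.

### Results

**Theorem 1.** There is a set $\mathcal E\subset(1,2)$ of Lebesgue measure zero with the following property. For each $q\in(1,2)\setminus\mathcal E$ there is $k=k(q)$ such that every $x\in I_q$ is of one of two types.

1. The point $x$ has at most countably many expansions, $N_n(x)\le(n+1)^k$ for all $n$, and
$$\lim_{r\to0}\frac{\log\nu_q(B(x,r))}{\log r}=\frac{\log2}{\log q}.$$
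2. We have $N_n(x)=(2/q)^{n+o(n)}$, the expansions of $x$ form a set of Hausdorff dimension $\log2/\log q-1$, one of them is normal, and
$$\lim_{r\to0}\frac{\log\nu_q(B(x,r))}{\log r}=1.$$

The points of type 1 form a compact set of Hausdorff dimension $d(q)$. The exceptional set satisfies
$$\dim_H(\mathcal E\cap(1,q_0])\le\max_{q\le q_0}d(q)<1\qquad(1<q_0<2).$$
If $q<\varphi$ is exponentially separated, for example $q=3/2$, then $q\notin\mathcal E$ and every interior point of $I_q$ is of type 2.

The lower bounds come from a general theorem. Two words are *incomparable* if neither is a prefix of the other. Call a nonempty compact set $G\subset\mathbb R$ *branching* if, for each $x\in G$, there are incomparable words $v,w$ with $T_vx,T_wx\in\operatorname{int}G$.

**Theorem 2.** Let $(\lambda,D)$ be exponentially separated and let $G$ be branching. If $x$ has a descendant in $G$, then
$$\lim_{n\to\infty}\frac1n\log N_n(x)=\log(\lambda|D|),\qquad \dim_H\pi^{-1}(x)=s-1,$$
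and $x$ has a normal coding. The limit is uniform on $G$.

**Corollary 3.** Every line of irrational slope that meets $(0,1)^2$ intersects the Sierpiński carpet in a set of Hausdorff and box dimension $\log8/\log3-1$. The same holds, with the value $\log3/\log2-1$, for the Sierpiński gasket with vertices $(0,0),(1,0),(0,1)$ and lines of irrational slope meeting the open triangle.

### Previously known results

*Almost every point.* Hochman [H] proved that $\nu_q$ has local dimension $1$ at $\nu_q$-almost every point under exponential separation. The recent proofs of the exact overlaps conjecture [O, KK1] give the almost sure local dimension of every self-similar measure on the line. These results do not apply to a prescribed point.

*Upper bounds at every point.* Under exponential separation and for $s\ge1$, Shmerkin's theorem [Sh] gives $N_n(x)\le(\lambda|D|)^{n+o(n)}$ for all $x$. The upper bounds in Theorem 2 and Corollary 3 are his. Simon and Xiao [SX] give a recent account of fibre dimensions, with a formula almost everywhere and an upper bound everywhere.

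*Lower bounds at every point.* For $q<\varphi$, Erdős, Joó and Komornik [EJK] showed that every interior point has a continuum of expansions. Feng and Sidorov [FS] proved exponential growth at a non-sharp rate, which Baker [B] improved for some bases. To my knowledge, the sharp rate at every interior point was known only where $\nu_q$ is known to have a continuous density. This covers $q<\sqrt2$ outside a set of dimension zero [Sh], and certain explicit bases [KK2]. For $q>\varphi$, Jordan, Shmerkin and Solomyak [JSS] found the local dimension $\log2/\log q$ on a subset of $U_q$. Theorem 1 shows that typically there is no third value, and no point where the limit fails to exist.

*Universal expansions.* Sidorov [Si] suggested that for non-Pisot $q<\varphi$ every interior point has an expansion containing all finite words. This was known for $q<\sqrt2$ with $q^2$ not Pisot [EK, Fe]. Theorem 1 proves it, with normal expansions, for all exponentially separated $q<\varphi$.

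Some arithmetic hypothesis is necessary. For Pisot $q$, Lebesgue-typical points have growth rate strictly below $2/q$ [FS]. For rational slopes, almost every slice of the carpet or gasket has dimension strictly below the value in Corollary 3 [MS, BFS].

### Method

We deduce the lower bound from the upper bound. If the descendants of a point cluster at most times, they use few digits, and the resulting restricted system violates Shmerkin's estimate. So they are often spread out, and we use this to improve any growth rate that is not yet maximal (§§2–3).

A separate entropy argument shows that, for typical $q$, every point with uncountably many expansions reaches a branching set (§§4–5).

Branching sets are modelled on the recurrent compact sets of Moreira and Yoccoz [MY]. Shmerkin's estimate was applied to subfamilies of words by Jordan and Rapaport [JR]. Section 4 was inspired by Wu's comparison of nearby projections [W].

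## 2. An upper bound for varying digit sets

Let $\hat E$ be the convex hull of $E$. We use the following special case of [Sh, Theorem 1.11 and Lemma 1.7].

**Shmerkin's theorem.** Let $(\lambda,D)$ be exponentially separated, and let $\tau$ be a uniquely ergodic homeomorphism of a compact metric space $\Omega$. Let $\omega\mapsto p_\omega$ be a locally constant family of probability vectors on $D$ with $0<p_\omega(d)\le\lambda$. Let $\mu_\omega$ be the law of $\pi(a)$, where the digits $a_t$ are independent with laws $p_{\tau^{t-1}\omega}$. Then, for every $\omega$,
$$\sup_x\mu_\omega(B(x,r))\le r^{1-o(1)}\qquad(r\to0).$$

Indeed, the measures $\mu_\omega$ are non-atomic and depend continuously on $\omega$, so the model is pleasant in the sense of [Sh]. The bound $p_\omega(d)\le\lambda$ makes all its $L^p$ dimensions, $p>1$, equal to $1$.

**Lemma 4.** Let $(\lambda,D)$ be exponentially separated and let $\varepsilon>0$. For all sufficiently large $n$, all $x$, and all $D_1,\dots,D_n\subset D$ with $\lambda|D_t|\ge1$,
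$$\#\{w\in D_1\times\dots\times D_n:T_wx\in\hat E\}\le e^{\varepsilon n}\prod_{t=1}^n\lambda|D_t|.$$

*Proof.* Consider the two-sided full shift whose letters are the sets $D'\subset D$ with $\lambda|D'|\ge1$. On it, let $M_n$ be the maximum over $x$ of the count above, and put
$$\phi_n=\log M_n-\sum_{t=1}^n\log(\lambda|D_t|).$$
These functions are continuous. They are subadditive because $f_d(\hat E)\subset\hat E$ for all $d\in D$. By Schreiber's theorem [Sc],
$$\lim_n\frac1n\max\phi_n=\sup_{\mathbb P\text{ ergodic}}\ \lim_n\frac1n\int\phi_n\,d\mathbb P.$$
By Kingman's theorem, it suffices to show that $\limsup\phi_n/n\le0$ almost surely for each ergodic $\mathbb P$.

The Jewett–Krieger theorem [Kr] identifies the shift with measure $\mathbb P$ with a uniquely ergodic homeomorphism of a finite set or Cantor set $\Omega$. The coordinate $D_1$ becomes a measurable function on $\Omega$. Given $\delta,\beta\in(0,1)$, choose a locally constant letter-valued function $D_1'$ that agrees with $D_1$ outside a set of measure less than $\delta$. Put
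$$p_\omega=(1-\beta)\operatorname{Unif}(D_1'(\omega))+\beta\operatorname{Unif}(D).$$
All weights lie in $(0,\lambda]$. By the ergodic theorem, for almost every $\omega$ and large $n$, each word in $D_1\times\dots\times D_n$ has probability at least
$$(1-\beta)^n(\beta/|D|)^{\delta n}\prod_t|D_t|^{-1}.$$
All cylinders with $T_wx\in\hat E$ project into an interval of length $2|\hat E|\lambda^n$. By Shmerkin's theorem, this interval has mass at most $\lambda^{n-o(n)}$. Hence
$$\limsup\phi_n/n\le-\log(1-\beta)+\delta\log(|D|/\beta).$$
Let $\delta\to0$ and then $\beta\to0$. ∎

The least distance between $\pi(v)$ and $\pi(w)$, over distinct $v,w\in D^n$, is non-increasing in $n$. So exponential separation passes to the block system with ratio $\lambda^m$ and digits $\lambda^{-m}\pi(u)$, $u\in D^m$. We will apply Lemma 4 to these systems.

## 3. Proof of Theorem 2

### 3.1. Preparation

Write $K^\kappa$ for the closed $\kappa$-neighbourhood of a set $K$.

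Cover $G$ by finitely many compact intervals $B_i$, each with incomparable words $v_i,w_i$ such that $T_{v_i}B_i$ and $T_{w_i}B_i$ lie in $\operatorname{int}G$. Let $K$ be the union of the intervals $T_uB_i$, where $u$ is a proper, possibly empty, prefix of $v_i$ or $w_i$.

Then $K\supset G$ is compact and has positive measure. Every $x\in K$ has a digit $d$ with $T_dx\in K$. For some $\kappa>0$, every point of $K^\kappa$ is carried into $G$ by a suffix of some $v_i$ or $w_i$. In particular $K^\kappa\subset E$, since each of its points has an infinite bounded chain of descendants.

Put
$$Z_n(x)=\#\{w\in D^n:T_wx\in K\},\qquad z_n=\min_{x\in K^\kappa}Z_n(x).$$
Then $Z_n(x)$ is non-decreasing in $n$, we have $z_{m_0}\ge2$ for some $m_0$, and $z_{m+n}\ge z_mz_n$. Also $z_n\le(\lambda|D|)^n$, because $\int Z_n=(\lambda|D|)^n|K|$. Therefore
$$0<g:=\lim_n\frac{\log z_n}n=\sup_n\frac{\log z_n}n\le h:=\log(\lambda|D|).$$
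The main task is to prove that $g=h$.

Let $m$ be large, and put $\Lambda=\lambda^m$ and $M=e^{hm}=\Lambda|D|^m$. In this section, constants $c,c_1,C$ do not depend on $m$.

Partition $\mathbb R$ into half-open intervals of length $\kappa\Lambda/4$, called *cells*. At most $C/\Lambda$ cells meet $E$. For each cell $Q$ meeting $K^\kappa$, choose a point of $Q\cap K^\kappa$ and a set $W(Q)\subset D^m$ of exactly $z_m$ words carrying that point into $K$. Then
$$T_uQ\subset K^{\kappa/4}\qquad(u\in W(Q)).\tag{1}$$

A *population* for $x$ is a sequence of nonempty sets $P_t\subset D^{mt}$, starting from the empty word, with $T_wx\in E$ for $w\in P_t$ and $P_{t+1}\subset P_t\times D^m$. Let $D_t\subset D^m$ be the set of blocks appended at step $t$. Define the *growth* and the *cost* of this step by
$$\gamma_t=|P_{t+1}|/|P_t|,\qquad b_t=\max(2,\Lambda|D_t|).$$

**Lemma 5.** Suppose that $\gamma_t\ge cb_t$ for all $t$, where $0<c\le1$. If $n\ge n_0(m)$, then at most half of the first $n$ steps satisfy $\gamma_t\ge(4/c)b_t$.

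*Proof.* Enlarge each $D_t$, if necessary, to $\lceil1/\Lambda\rceil$ elements. Lemma 4 for the block system gives $\prod_{t<n}\gamma_t=|P_n|\le2^n\prod_{t<n}b_t$. If the conclusion failed, we would have $\prod_{t<n}(\gamma_t/b_t)>(4/c)^{n/2}c^{n/2}=2^n$. ∎

### 3.2. A better rate almost everywhere

**Lemma 6.** There is $\eta\in(0,1)$ such that, for Lebesgue almost every $x\in K^{\kappa/2}$,
$$\liminf_n\frac1n\log Z_n(x)\ge(1-\eta)g+\eta h.$$

*Proof.* Let $J_t$ be the dyadic interval containing $x$ whose length lies in $(\kappa\Lambda^t/8,\kappa\Lambda^t/4]$, and let $x_t$ be its left endpoint. Fix $J_0$ meeting $K^{\kappa/2}$, and choose $x$ uniformly in $J_0$. We construct a population such that $P_t$ depends only on $J_t$ and
$$T_wJ_t\subset K^\kappa\qquad(w\in P_t).\tag{2}$$

The *safe extension* of a set $P'\subset P_t$ consists of the words $wu$ with $w\in P'$ and $u\in W(Q)$, where $Q$ is the cell containing $T_wx_{t+1}$. By (1), it preserves (2).

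Let $\beta\in(0,1/4)$ be a constant, chosen below. The constants $c,c_1,C$ will not depend on $\beta$. Group the words $w\in P_t$ by the cell containing $T_wx_t$. Call a group *heavy* if it has more than $\Lambda|P_t|/\beta$ words. There are at most $\beta/\Lambda$ heavy groups. Note that replacing $x_t$ by another point translates all the points $T_wx_t$ by the same amount.

*Concentrated steps.* If at least half of $P_t$ lies in heavy groups, let $P_{t+1}$ be the safe extension of those words. After translation, each group occupies at most two cells. For $m$ so large that $\beta z_m\ge1$, this gives
$$\gamma_t\ge z_m/2,\qquad b_t\le2\beta z_m,\qquad \gamma_t\ge b_t/(4\beta).\tag{3}$$

*Spread steps.* Otherwise, let $P'$ be the set of words outside heavy groups, so that $|P'|\ge|P_t|/2$. For $y\in J_t$ put $F(y)=\sum_{w\in P'}Z_m(T_wy)$. We claim that
$$\frac1{|J_t|}\int_{J_t}F\ge2c_1M|P_t|,\qquad \sup_{J_t}F\le C\beta^{-1}M|P_t|.\tag{4}$$

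For the first bound, note that $T_wJ_t$ is an interval in $E$ of length between $\kappa/8$ and $\kappa/4$. So it contains $f_v(E)$ for a word $v$ of some fixed length $k_0$. It therefore contains $f_u(K)$ for at least $|D|^{m-k_0}$ words $u\in D^m$, and each of these sets has measure $\Lambda|K|$.

For the second bound, fix $y$ and $u\in D^m$. The condition $T_wy\in f_u(K)$ confines $T_wx_t$ to a bounded number of cells. It therefore holds for at most $C\Lambda|P_t|/\beta$ words $w\in P'$. Summing over $u$ proves (4).

By (4), we have $F(y)\ge c_1M|P_t|$ on a subset of $J_t$ of relative measure at least $4\eta:=c_1\beta/C$. If $J_{t+1}$ contains such a point $y$, call the step *lucky*, fix one such $y$, and put
$$P_{t+1}=\{wu:w\in P',\ u\in D^m,\ T_{wu}y\in K\}.$$
This preserves (2), and $\gamma_t\ge c_1M\ge c_1b_t$. If a spread step is not lucky, let $P_{t+1}$ be the safe extension of $P_t$. Then $\gamma_t=z_m$ and $b_t\le Cz_m$.

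In all cases $\gamma_t\ge cb_t$, with $c\le1$ independent of $m$ and $\beta$. Now set $\beta=c/16$. This fixes $\eta$ independently of $m$. By (3) and Lemma 5, at least half of the first $n$ steps are spread, for every $x$ and all large $n$.

Given $J_t$, a spread step is lucky with probability at least $4\eta$. By the strong law for bounded martingale differences, almost surely at least $\eta n$ of the first $n$ steps are lucky for all large $n$. Since $M\ge z_m$, we then have
$$Z_{mn+m_0}(x)\ge|P_n|\ge C^{-n}z_m^{(1-\eta)n}M^{\eta n}.$$
So the lower limit in the lemma is at least $(1-\eta)m^{-1}\log z_m+\eta h-m^{-1}\log C$ almost everywhere. Let $m\to\infty$. ∎

### 3.3. From almost everywhere to everywhere

Suppose that $g<h$, and choose $g_1$ with $g<g_1<(1-\eta)g+\eta h$. By Lemma 6, the measure of
$$Y_m=\{x\in K^{\kappa/2}:Z_m(x)<e^{g_1m}\}$$
tends to zero as $m\to\infty$.

Every cell meeting $K^{\kappa/4}$ lies in $K^{\kappa/2}$. Call such a cell *bad* if it is contained in $Y_m$, and *good* otherwise. There are at most $C|Y_m|/\Lambda$ bad cells. Each good cell $Q$ has a set $W'(Q)\subset D^m$ of exactly $z'=\lceil e^{g_1m}\rceil$ words $u$ with $T_uQ\subset K^{\kappa/4}$.

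Fix any $x\in K$. We construct a population with $T_wx\in K^{\kappa/4}$ for all $w\in P_t$.

- If at least half of the words $w\in P_t$ have $T_wx$ in bad cells, keep those words and extend them by the sets $W(Q)$. Then $\gamma_t\ge z_m/2$ and $b_t\le\max(2,C|Y_m|z_m)$.
- Otherwise, keep the words in good cells and extend them by the sets $W'(Q)$. Then $\gamma_t\ge z'/2$ and $b_t\le Cz'$.

For steps of the first kind, $\gamma_t/b_t$ tends to infinity with $m$, uniformly in $x$ and $t$. For steps of the second kind, it is bounded below independently of $m$. By Lemma 5, for large $m$ and $n\ge n_0(m)$, at least half of the first $n$ steps are of the second kind. Since $z'\ge z_m$,
$$z_{mn+2m_0}\ge\min_{x\in K}|P_n|\ge2^{-n}(z_mz')^{n/2}.$$
Letting $n\to\infty$ and then $m\to\infty$ gives $g\ge(g+g_1)/2$, a contradiction. Hence $g=h$.

### 3.4. Completion of the proof

Prefixing a fixed word affects none of the lower bounds, nor normality. So we may assume $x\in K$. Then $z_n\le N_n(x)\le e^{hn+o(n)}$, where the upper bound is Lemma 4 and holds for all $x$. This proves the limit and its uniformity, and gives $\dim_H\pi^{-1}(x)\le s-1$.

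The fibre $\pi^{-1}(x)$ contains the boundary of a regular $z_m$-ary tree whose edges are blocks of length $m$. This boundary has dimension at least $\log z_m/(m\log(1/\lambda))$, which tends to $s-1$.

For normality, call a word *$(\varepsilon,l)$-normal* if every word of length $j\le l$ occurs in it with frequency within $\varepsilon$ of $|D|^{-j}$. Let $A_m\subset D^m$ be the set of words that fail this condition. Then $|A_m|/|D|^m\to0$.

Fix $m$ large. By Lemma 4, for large $n$, the number of $w\in D^{mn}$ with $T_wx\in K$ and at least $\varepsilon n$ blocks in $A_m$ is at most
$$2^n\cdot2^nM^n\left(\frac{\max(2,\Lambda|A_m|)}M\right)^{\varepsilon n}\le(M/2)^n<z_{mn}.$$
So there are arbitrarily large lengths at which every $x\in K$ is carried back into $K$ by a $(3\varepsilon,l)$-normal word. Concatenate such words, letting $\varepsilon\to0$ and $l\to\infty$ slowly. The result is a normal coding of $x$. ∎

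### 3.5. Intervals and slices

**Lemma 7.** Let $(\lambda,D)$ be exponentially separated, with $E=[a,b]$. Suppose that each $x\in(a,b)$ has incomparable words $v,w$ with $T_vx,T_wx\in(a,b)$. Then the conclusions of Theorem 2 hold at every $x\in(a,b)$.

*Proof.* Let $G=[a+\delta,b-\delta]$ with $\delta$ small. The map $T_{\min D}$ fixes $a$ and expands by $1/\lambda$. So each point of $(a,a+\delta]$ has a descendant in $(a+\delta,a+\delta/\lambda]\subset\operatorname{int}G$. The same argument applies near $b$. Hence every point of $(a,b)$ has a descendant in $\operatorname{int}G$, and $G$ is branching. ∎

*Proof of Corollary 3.* The planar coding maps preserve the Hausdorff dimension of subsets, since a set of diameter $\lambda^n$ meets boundedly many pieces of level $n$. Lemma 4 gives the upper bound for box dimension. So it suffices to verify the hypotheses of Lemma 7 for the projected systems.

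For the carpet, by symmetry we may take the line to be a level set of $(x,y)\mapsto x+\alpha y$, with $\alpha\in(0,1)$ irrational. Then
$$\lambda=\tfrac13,\qquad D=\{i+\alpha j:0\le i,j\le2,\ (i,j)\ne(1,1)\},\qquad E=[0,1+\alpha].$$

Let $r$ be a large continued fraction denominator of $\alpha$, and choose $n$ with $3^n\le r<3^{n+1}$. Integers $(i,j)\ne(0,0)$ with $|j|<3^n$ satisfy $|i+\alpha j|\ge1/(2r)$. This gives exponential separation.

The rows $j=0,1,2$ contain a digit $d$ with $T_dx\in\operatorname{int}E$ when $3x$ lies, respectively, in
$$(0,3+\alpha),\qquad(\alpha,1+2\alpha)\cup(2+\alpha,3+2\alpha),\qquad(2\alpha,3+3\alpha).$$
So there are two such digits whenever $3x\in(\alpha,3+2\alpha)$. Every other interior point reaches this range by repeating the smallest or the largest digit.

For the gasket, an affine change of coordinate gives $\lambda=1/2$, $D=\{0,\alpha,1\}$ and $E=[0,1]$, with $\alpha\in(0,1)$ irrational. Separation follows as before. Two digits lead to interior points when $2x\in(\alpha,1+\alpha)\setminus\{1\}$. Every interior point reaches the range $2x\in(\alpha,1+\alpha)$ by repeating the digit $0$ or $1$. If it lands at $x=1/2$, apply $T_\alpha$ and start again from the irrational point $1-\alpha$, which cannot land at $1/2$. ∎

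## 4. Many expansions of one point cannot all branch rarely

From now on $D=\{0,1\}$ and $I=I_{1/\lambda}$. Let $\sigma$ denote the shift, and put
$$S_\lambda=\Big(\lambda,\frac{\lambda^2}{1-\lambda}\Big).$$
For $x\in\operatorname{int}I$, at least one of $T_0x,T_1x$ lies in $\operatorname{int}I$. Both do exactly when $x\in S_\lambda$.

A sequence $a$ is *interior* if it does not end in $0^\infty$ or $1^\infty$. A time $t\ge0$ is a *switch* of $a$ if $\pi_\lambda(\sigma^ta)\in S_\lambda$. If $a$ is interior and $t$ is not a switch, then
$$\pi_\lambda(\sigma^ta)\le\lambda\ \text{ if }a_{t+1}=0,\qquad \pi_\lambda(\sigma^ta)\ge\frac{\lambda^2}{1-\lambda}\ \text{ if }a_{t+1}=1.\tag{5}$$

We define *forks*, which are sets of words of a common finite or infinite length. A $0$-fork is a single word. An $(R+1)$-fork is the union of two $R$-forks whose members begin with $v0$ and $v1$ respectively, for some word $v$. The words $v$ arising in this recursion are the *nodes*. An $R$-fork has $2^R$ members, and each passes through $R$ nodes of distinct lengths.

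**Proposition 8.** Let $1/2<\lambda_0<2^{-2/3}$ and $d>d(1/\lambda_0)$. There are a compact interval $J$ with $\lambda_0$ in its interior, an integer $R$, and $\theta>0$ such that the following set $X$ has Hausdorff dimension at most $d$.

The set $X$ consists of those $\lambda\in J$ for which some point has an $R$-fork of interior expansions, each with upper density of switches less than $\theta$.

We use the transversality theorem of Peres and Solomyak [PS]. It provides $\delta>0$ such that every $p(z)=1+\sum_{j\ge1}b_jz^j$ with $b_j\in\{-1,0,1\}$ satisfies
$$p(z)<\delta\ \Longrightarrow\ p'(z)<-\delta\qquad(0\le z\le2^{-2/3}).\tag{6}$$

The idea of the proof is that some member of the fork nearly determines $\lambda$, while that member itself has few possible prefixes.

*Proof.* **Step 1: counting prefixes.** Fix $d(1/\lambda_0)<d_1<d_2<d$. Let $V$ be the subshift of all sequences satisfying (5) at $\lambda_0$ for every $t$.

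The gap in (5) makes $\pi_{\lambda_0}$ bi-Lipschitz on $V$. A sequence satisfying all these inequalities strictly is a unique expansion, so $\pi_{\lambda_0}(V)\setminus U_{1/\lambda_0}$ is countable. The Hausdorff dimension of a subshift is its entropy divided by $\log(1/\lambda_0)$ [Fu]. Hence, for some $l$, the subshift $V$ has at most $\lambda_0^{-d_1l}$ words of length $l$.

By compactness, there are $l'\ge l$ and a compact interval $J\subset(1/2,2^{-2/3})$ around $\lambda_0$ with the following property. Any sequence satisfying (5) for $0\le t<l'$, at some $\lambda\in J$, begins with a word of $V$ of length $l$. Shrink $J$ so that $\lambda_0^{-d_1}\le\rho^{-d_2}$ for all $\rho\in J$.

Now prescribe at most $\theta N$ switch times in $[0,N)$, and cut $[0,N)$ into blocks of length $l$. Each block carries a word of $V$, unless it starts within $l'$ steps before a switch or before $N$. So, as $\lambda$ ranges over $J$, the interior sequences with these switch times have at most
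$$\rho^{-d_2N}\,2^{3l'(\theta N+1)}\tag{7}$$
prefixes of length $N$, for any $\rho\in J$.

**Step 2: a random parameter.** Below, $c,C,m_1,u_0$ and the constants in $O(\cdot)$ and $\asymp$ depend only on $J$. Terms $O_*(1)$ are bounded independently of $N$. We will choose a large integer $m\ge m_1$, set $R=m^24^m$, and finally choose $\theta$.

Fix an $R$-fork of finite words, of length $n_0$, with members indexed by $\xi$. Let $X_N$ be the set of $\lambda\in J$ for which these words extend to interior expansions $a^\xi$ of a common point, each with at most $\theta N$ switches before time $N$. There are countably many finite forks. So it suffices to bound the dimension of $\liminf_NX_N$.

Split $J$ into $N$ equal intervals. Fix one of them, $J'$, with left endpoint $\rho$. Then $z^u\asymp\rho^u$ for $z\in J'$ and $0\le u\le N$.

Also fix a *pattern*. This specifies, for each $\xi$, the switch times $t<N$ of $a^\xi$ and the digits $a^\xi_{t+1}$ at those times. There are at most $\exp(2^R\epsilon(\theta)N)$ patterns, where $\epsilon(\theta)\to0$ as $\theta\to0$.

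Among the parameters in $X_N\cap J'$ that realize this pattern, take a maximal set $\mathcal F$ with mutual distances greater than $\rho^N$. Assume it is nonempty, and fix witnesses $a^\xi(\lambda)$ for each $\lambda\in\mathcal F$. Choose $\lambda$ uniformly at random from $\mathcal F$.

Let $A^\xi_t$ be the prefix of $a^\xi$ of length $t$. Let $L_u$ be the dyadic interval containing $\lambda$ whose length lies in $(\rho^u/2,\rho^u]$. Write $\mathbb H$ for entropy and $\mathbb I$ for mutual information. We will prove that, for some $\xi$,
$$\mathbb H(L_N\mid A^\xi_N)\le CN/m+O_*(1).\tag{8}$$

**Step 3: one expansion and the parameter determine the others.** Let $a,b$ be two members of the random fork whose longest common prefix has length $n$. Write $A_t,B_t$ for their prefixes. We claim that there is $m_1$ such that, for large $N$, for $t=n+u$ and $t+m_1\le N$,
$$B_t\text{ is a function of }(A_{t+m_1},L_{u+m_1}).\tag{9}$$

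Suppose that two outcomes $(\lambda,a,b)$ and $(\lambda',a',b')$ give the same value of this pair. We have $\pi_\lambda(\sigma^na)=\pi_\lambda(\sigma^nb)$, and likewise with primes. Since $\pi_z$ is uniformly Lipschitz in $z$,
$$|\pi_\lambda(\sigma^nb)-\pi_\lambda(\sigma^nb')|\le C\rho^{u+m_1}.$$

Suppose that $b$ and $b'$ first differ in position $j+1\le t$. Then $j\ge n$. Since the two outcomes share a pattern, $j$ is not a switch of either sequence. By (5),
$$|\pi_\lambda(\sigma^jb)-\pi_\lambda(\sigma^jb')|\ge|S_\lambda|-C/N\ge c.$$
So the left side of the preceding display is at least $c\rho^u$. This is impossible for large $m_1$, which proves (9).

**Step 4: choosing two members.** Let $u$ range over $u_0\le u\le N-n_0-m$, where $u_0$ is fixed in Step 5. For a node of length $n$ on the member $\xi$, put
$$\iota_\xi(n,u)=\mathbb I(A^\xi_{n+u+m};L_{u+m}\mid A^\xi_{n+u},L_u).$$
For fixed $t$, telescoping in each residue class of $u$ modulo $m$ gives
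$$\sum_u\mathbb I(A^\xi_{t+m};L_{u+m}\mid A^\xi_t,L_u)\le m\,\mathbb H(A^\xi_{t+m}\mid A^\xi_t)\le m^2.$$
Hence $\sum_n\sum_u\iota_\xi(n,u)\le m^2N$, where $n$ runs over the lengths of the $R$ nodes on $\xi$.

Call $\xi$ *active* at a node of length $n$ if $\sum_u\iota_\xi(n,u)>4^{-m}N$. Since $R=m^24^m$, no member is active at all its nodes.

It follows that some node has an inactive member on each of its two sides. Otherwise we could descend the fork, always choosing a side whose members are all active at the current node, and reach a member active at every node.

Fix such a node, of length $n$, and such members $a=a^\xi$ and $b=a^\zeta$. With $\iota(u)=\iota_\xi(n,u)+\iota_\zeta(n,u)$, we have
$$\sum_u\iota(u)\le2\cdot4^{-m}N.\tag{10}$$

**Step 5: small information forces small variance.** Fix $u$, and put
$$t=n+u,\qquad\mathcal C=(A_t,B_t,L_{u+m_1}),\qquad\mathcal D=(\mathcal C,L_{u+m}).$$
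By the chain rule and (9),
$$\mathbb I(A_{t+m};L_{u+m}\mid\mathcal C)\le\mathbb I(A_{t+m};L_{u+m}\mid A_t,L_{u+m_1})\le\iota_\xi(n,u).$$
The symmetric inequality holds for $B$.

Define
$$Y=\pi_\rho(b_{t+1}\dots b_{t+m})-\pi_\rho(a_{t+1}\dots a_{t+m}).$$
Its two terms are bounded functions of $B_{t+m}$ and of $A_{t+m}$. Applying Pinsker's inequality to each term gives
$$\mathbb E\big|\mathbb E[Y\mid\mathcal D]-\mathbb E[Y\mid\mathcal C]\big|^2\le C\iota(u).\tag{11}$$

Next consider the function
$$\psi(z)=z^{-u}\sum_{j=1}^u(a_{n+j}-b_{n+j})z^j,$$
which is determined by $\mathcal C$. Since $a$ and $b$ expand the same point, for $N\ge2^m$ we have
$$\psi(\lambda)=\pi_\lambda(\sigma^tb)-\pi_\lambda(\sigma^ta)=Y+O(\rho^m).\tag{12}$$

Write $\psi(z)=\pm z^{1-u}p(z)$ with $p$ as in (6). Since $\psi(\lambda)$ is bounded, $|p|\le C\rho^u$ on the interval $L_u\cap J'$. If $u_0$ is large, then on this interval (6) gives $\delta<|p'|\le C$, and also $u|p(z)|/z\le\delta/2$. Thus
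$$|\psi'|\asymp\rho^{-u}\quad\text{on }L_u\cap J'.\tag{13}$$

By (13), $\psi(\lambda)$ varies by $O(\rho^m)$ on each atom of $\mathcal D$. So (12) gives $\psi(\lambda)=\mathbb E[Y\mid\mathcal D]+O(\rho^m)$. Combining this with (11) and the lower bound in (13), we obtain
$$\mathbb E\operatorname{Var}(\lambda\mid\mathcal C)\le C\rho^{2u}\,\mathbb E\operatorname{Var}(\psi(\lambda)\mid\mathcal C)\le C\rho^{2u}\big(\iota(u)+\rho^{2m}\big).$$

An integer-valued random variable has entropy at most its variance plus an absolute constant, by comparison with a discrete Gaussian. Apply this to the index of $L_{u+m}$ on each atom of $\mathcal C$. Since $\rho>1/2$,
$$\mathbb H(L_{u+m}\mid\mathcal C)\le C(1+4^m\iota(u)).$$
By (9), $\mathcal C$ is determined by $(A_N,L_{u+m_1})$. Also $\mathbb H(L_{u+m_1}\mid L_u)\le C$. Therefore
$$\mathbb H(L_{u+m}\mid A_N)-\mathbb H(L_u\mid A_N)\le C(1+4^m\iota(u)).$$
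Sum over $u$. The left side telescopes to $m\,\mathbb H(L_N\mid A_N)-O_*(1)$. By (10), the right side sums to at most $CN$. This proves (8).

**Step 6: covering.** The interval $L_N$ determines $\lambda\in\mathcal F$. So (7) and (8) give
$$\log|\mathcal F|=\mathbb H(L_N)\le d_2N\log(1/\rho)+3l'\theta N+CN/m+O_*(1).$$
The closed intervals of radius $\rho^N$ around the points of $\mathcal F$, taken over all $J'$ and all patterns, cover $X_N$. The sum of the $d$-th powers of their lengths is at most
$$O_*(1)\,N\exp\Big(N\big[-\tfrac23(d-d_2)\log2+C/m+3l'\theta+2^R\epsilon(\theta)\big]\Big).$$
Choose $m$ large, and then $\theta$ small, so that the bracket is negative. The sum then tends to zero, and hence $\dim_H\liminf_NX_N\le d$. ∎

## 5. Proof of Theorem 1

### 5.1. Counting determines local dimension

For every $q\in(1,2)$ and $x\in I$, with closed balls,
$$2^{-n}N_n(x)\le\nu_q(B(x,|I|\lambda^n))\le C(n+1)2^{-n}N_n(x).\tag{14}$$
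The lower bound is immediate. For the upper bound, we count the words $w$ of length $n$ for which $f_w(I)$ meets the ball but does not contain $x$.

Let $v$ be the shortest prefix of such a word with $x\notin f_v(I)$. There are at most $2\sum_{j<n}N_j(x)\le2nN_n(x)$ possibilities for $v$. If $x$ lies to the left of $f_v(I)$, then $\pi(w)-\pi(v)\le|I|\lambda^n$. So all digits of $w$ after $v$ are $0$, except for a bounded number at the end. If $x$ lies to the right, they are $1$, with the same exception. Each $v$ therefore accounts for boundedly many words $w$, which proves (14).

By (14), both assertions about local dimension follow from those about $N_n(x)$.

### 5.2. Bases below the golden ratio

Let $q<\varphi$ be exponentially separated. Then $(\lambda,1]\subset S_\lambda$. Iterating $T_0$ carries every point of $(0,\lambda]$ into $(\lambda,1]$. By symmetry, every interior point has a descendant in $S_\lambda$. Lemma 7 shows that every interior point is of type 2. The two endpoints have unique expansions and are of type 1.

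### 5.3. The remaining bases

Note that $1/\varphi<2^{-2/3}$. Take $J,R,\theta,X$ from Proposition 8, and let $\lambda\in J\setminus X$ be exponentially separated. Choose an integer $m$ with $(R+1)/m<\theta$.

Say that a fork of finite words is *admissible* for $x$ if $T_wx\in I$ for all its members. Call it *strictly admissible* if all these points lie in $\operatorname{int}I$. Let $O$ be the open set of points that have a strictly admissible $(R+2)$-fork of words of length $m$.

**Claim 1.** If $y\in\operatorname{int}I$ has no descendant in $O$, then $y$ has an interior expansion with upper density of switches less than $\theta$.

Consider the tree of words $w$ with $|w|\le m$ and $T_wy\in\operatorname{int}I$. If every path of length $m$ passed through at least $R+2$ vertices with two children, the tree would contain an $(R+2)$-fork. Since $y\notin O$, some path has at most $R+1$ switches. Follow this path and repeat from its endpoint. This proves the claim.

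**Claim 2.** If $x$ has an admissible $(R+2)$-fork of words of any finite length, then there are incomparable words $v,w$ with $T_vx,T_wx\in O$.

By exponential separation, the members of the fork send $x$ to distinct points. So at most two of them send $x$ to an endpoint of $I$. The fork is a disjoint union of four $R$-forks, and at least two of these are therefore strictly admissible.

In each of those two, some member sends $x$ to a point with a descendant in $O$. Otherwise, Claim 1 would extend all its members to expansions showing that $\lambda\in X$. The two resulting words are incomparable, which proves the claim.

Now let $x\in I$, and suppose first that $x$ has an admissible $(R+2)$-fork. By Claim 2, it has a descendant in $O$. Every point of $G=\overline O$ has an admissible $(R+2)$-fork, because there are finitely many forks of length $m$. By Claim 2 again, $G$ is branching. Theorem 2 shows that $x$ is of type 2.

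Suppose instead that $x$ has no admissible $(R+2)$-fork. A set of words of length $n$ containing no $j$-fork has at most $\sum_{i<j}\binom ni$ elements. This is the usual Sauer–Shelah induction: split the set by the first digit, and note that one of the two parts contains no $(j-1)$-fork. Hence $N_n(x)\le(n+1)^{R+1}$.

Moreover, an uncountable closed set of sequences contains a perfect set, and so contains forks of every height. Thus $x$ has at most countably many expansions, and it is of type 1.

The points of type 2 are exactly those in the open set $\bigcup_wf_w(O)$. So the points of type 1 form a compact set, which contains $U_q$. A nonempty countable compact set of expansions has an isolated element, so every point of type 1 lies in some $f_w(U_q)$. The set of such points therefore has dimension $d(q)$.

Finally, let $\mathcal E$ be the set of bases for which these conclusions fail. Given $q_0<2$ and $d>\max_{q\le q_0}d(q)$, cover $\{1/q:\varphi\le q\le q_0\}$ by finitely many intervals $J$ from Proposition 8. The bases without exponential separation form a set of dimension zero, so $\dim_H(\mathcal E\cap(1,q_0])\le d$. Letting $d$ decrease gives the stated bound. In particular, $\mathcal E$ has Lebesgue measure zero. ∎
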